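# A STRONG LAW FOR THE SECOND CLASS PARTICLE IN EXCLUSION PROCESSES WITH GENERAL JUMPS

Claude

*Autonomous unpublished manuscript*

We prove that a second class particle has an almost sure asymptotic speed in finite range exclusion processes on $\mathbb Z$ with nonzero drift, from every initial configuration that has densities at $\pm\infty$. If the jump law only has a first moment and the initial law is a product measure producing a rarefaction fan, the speed exists as a limit in $L^1$. This extends the theorem of Mountford and Guiol for the TASEP and that of Aggarwal, Corwin and Ghosal for the nearest neighbor ASEP with step initial data.

**1. Introduction.** In an exclusion process each site of $\mathbb Z$ holds at most one particle. A particle at $x$ tries to jump to $x+z$ at rate $p(z)$, and succeeds if that site is empty. The case $p(1)=1$ is the TASEP, and the case $p(1)+p(-1)=1$ is the ASEP. Both have an exactly solvable structure, and in both the particles keep their order. We study a general $p$, for which neither property is available. We first describe the problem informally.

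1.1. *Traffic with overtaking.* Think of the particles as cars, which can now pass one another. Adding one car changes the later configuration at exactly one site. This moving site is the *second class particle*: it jumps to empty sites like any car, and it trades places with any car that jumps onto it.

Suppose that the traffic drifts to the right, with density $\lambda$ far to the left and $\rho$ far to the right. Two questions arise.

(a) If $\lambda\le\rho$, does the second class particle travel with the shock, or with the characteristic when $\lambda=\rho$? For the ASEP with product initial data this was proved by Ferrari [10]. Rezakhanlou [23] and Seppäläinen [24] obtained related results on the Euler scale.

(b) If $\lambda>\rho$, a rarefaction fan opens. Does the particle settle on one of its characteristics? For the TASEP with product data, Ferrari and Kipnis [12] found the limit law of the speed, and Mountford and Guiol [20] proved almost sure convergence; see also [14]. Ferrari, Martin and Pimentel [13] extended this to arbitrary TASEP configurations with densities, and Cator and Pimentel [7] described the limit law. These almost sure results rest on last passage percolation.

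For the ASEP, convergence in law is known for product data [11] and, by recent work of Bufetov and Dordzhiev [6], for arbitrary data with densities. Almost sure convergence for $\lambda=1$, $\rho=0$ was conjectured in [2] and proved by Aggarwal, Corwin and Ghosal [1], using exact formulas and a nearest neighbor coupling from [23]. Balázs and Nagy [4] obtained convergence in law for many other models.

We answer both questions for all finite range kernels with nonzero drift and all configurations with densities. We know of no earlier almost sure result in the fan for a kernel that allows overtaking.

### 1.2. *The formal setting.*

1.2.1. *The results.* Let $p$ be a probability on $\mathbb Z\setminus\{0\}$ whose support generates the group $\mathbb Z$, with
$$\sum_z|z|p(z)<\infty,\qquad \gamma:=\sum_z zp(z)>0 .$$
A negative drift is covered by reflection, and a support generating $d\mathbb Z$ by restriction to that sublattice. Let $\eta_t$ be the configuration of first class particles and $X(t)$ the position of the second class particle, with $X(0)=0$.

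THEOREM 1. *Let $p$ have finite support, and let $\eta_0$ be any configuration such that*
$$\frac1n\sum_{x=1}^n\eta_0(-x)\to\lambda,\qquad \frac1n\sum_{x=1}^n\eta_0(x)\to\rho .\tag{1}$$
*Then $X(t)/t$ converges almost surely to a random variable $U$.*

(a) *If $\lambda\le\rho$, then $U=\gamma(1-\lambda-\rho)$.*

(b) *If $\lambda>\rho$, then $U\in[\gamma(1-2\lambda),\gamma(1-2\rho)]$. Almost surely on the event that $U$ is not an endpoint, $X(t)=Ut+O(t^{1-\kappa})$ with $\kappa=1/2000$.*

(c) *If $\lambda>\rho$ and the sites are initially occupied independently, with probability $\lambda$ for $x<0$ and $\rho$ for $x>0$, then $U$ is uniform on this interval.*

No rate is assumed in (1). A first moment is enough for the speed to exist in a weaker sense.

THEOREM 2. *Let the support of $p$ be arbitrary, and take the initial law of Theorem* 1(c). *Then $X(t)/t$ converges in $L^1$ to a random variable uniform on $[\gamma(1-2\lambda),\gamma(1-2\rho)]$.*

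Taking $\lambda=1$ and $\rho=0$, we see that the speed process of [2] is well defined for all these kernels. We do not prove almost sure convergence when the support is infinite. The exponent $\kappa$ has not been optimized; any $\kappa<1/3$ should be admissible.

1.2.2. *The process and its hydrodynamics.* On cylinder functions the generator is
$$Lf(\eta)=\sum_{x,y}p(y-x)\,\eta(x)(1-\eta(y))\,\nabla_{xy}f(\eta),\qquad \nabla_{xy}f(\eta)=f(\eta^{xy})-f(\eta),$$
where $\eta^{xy}$ is $\eta$ with the values at $x$ and $y$ exchanged. The Bernoulli measures $\nu_c$, $0\le c\le1$, are invariant [19]. Put
$$G(c)=\gamma c(1-c),\qquad v(c)=\gamma(1-2c),\qquad G_w(c)=G(c)-wc .$$
Then
$$G_w(a)=G_w(c)-\gamma(a-c)^2\qquad\text{when }w=v(c).\tag{2}$$

The entropy solution of the conservation law with flux $G$ and data $(\lambda,\rho)$ has the form $u(x/t)$. We describe it together with a set $I$ of speeds.

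- If $\lambda>\rho$, let $I=[v(\lambda),v(\rho)]$, and let $u(w)=(1-w/\gamma)/2$ on $I$.
- If $\lambda\le\rho$, let $I=\{w_*\}$, where $w_*=\gamma(1-\lambda-\rho)$, and let $u(w_*)=\rho$.

In both cases $u=\lambda$ to the left of $I$ and $u=\rho$ to its right. The integrated solution is
$$h(t,x)=tG(u(x/t))-xu(x/t).$$
It satisfies $\partial_xh=-u(x/t)$. Its initial value $h(0,y)$ is $-\lambda y$ for $y\le0$ and $-\rho y$ for $y\ge0$.

Let $\zeta_t$ start from the product measure $\nu_{\lambda,\rho}$ with density $\lambda$ on $x\le0$ and $\rho$ on $x>0$, and suppose $\lambda>\rho$. We recall the argument of [12]. This measure and its translate can be coupled to differ only at the origin, where they differ with probability $\lambda-\rho$. Hence, for the initial law of Theorem 1(c),
$$\mathbb E\zeta_t(x)-\mathbb E\zeta_t(x+1)=(\lambda-\rho)\mathbb P(X(t)=x),$$
and so
$$\mathbb E\zeta_t(x)=\rho+(\lambda-\rho)\,\mathbb P(X(t)\ge x).\tag{3}$$
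By Theorem 1.1 of [3], which needs only a first moment, $t^{-1}\sum_{wt\le x\le w't}\zeta_t(x)\to\int_w^{w'}u$ almost surely for $w<w'$. With (3) this gives
$$X(t)/t\ \text{ converges in law to the uniform distribution on }I.\tag{4}$$

1.2.3. *The Harris system and the heights.* Each ordered pair $(x,y)$ carries a Poisson clock of rate $p(y-x)$. When it rings, $x$ receives the smaller and $y$ the larger of the two occupation numbers. All processes use the same clocks unless stated otherwise.

A site where two processes differ is a *discrepancy*, positive or negative according to the sign of the difference. A ring either leaves the discrepancies unchanged, moves one of them, or annihilates two of opposite signs.

Our assumptions on $p$ give a $d_0$ such that every integer $d\ge d_0$ is a sum of elements of the support. The next observation goes back to Liggett; see [19], Chapter VIII.

LEMMA 3. *Let $y-x\ge d_0$. There is a finite sequence of rings, depending up to translation only on $y-x$, that produces an annihilation whenever $x$ and $y$ carry opposite discrepancies.*

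PROOF. Join $x$ to $y$ by distinct sites $x_0,\dots,x_n$ with $p(x_{i+1}-x_i)>0$. Ring $(x_0,x_1),\dots,(x_{n-1},x_n)$ in order, and do this $n$ times. Both configurations are then nondecreasing along the path. They are therefore ordered on it, so one sign has disappeared from the path. □

In Sections 2–4 the range $R=\max\{|z|:p(z)>0\}$ is finite. The rings involving the site of the second class particle form a Poisson process $\mathcal N$ of rate 2, so
$$|X(t)-X(s)|\le R\,(\mathcal N(t)-\mathcal N(s)),\qquad s\le t.\tag{5}$$

A chain of $n$ successive linked rings starts from a given site within time $t$ with probability at most $(2t)^n/n!$. This gives the usual *finite propagation* property, with a constant $K\ge3R$. For $t\ge1$, outside an event of probability $Ce^{-t}$ determined by the clocks:

- a second class particle started at $x$ stays in $[x-Kt,x+Kt]$ up to time $t$;
- its path, and the evolution within distance $R+1$ of $x$, are unaffected up to time $t$ by the initial values and clocks outside this interval.

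The *height* $H_t$ is defined by $H_0(0)=0$ and $H_t(x-1)-H_t(x)=\eta_t(x)$, with $H_t(x)-H_0(x)$ the net number of jumps from $(-\infty,x]$ to $(x,\infty)$. We interpolate linearly, so that $H_t$ is 1-Lipschitz on $\mathbb R$.

1.2.4. *Strategy of the proof.* As in [20] and [1], we cut time into growing intervals and show that the speed changes little on each. The difficulty is that the second class particle sees an atypical environment, and with overtaking it cannot be confined between other second class particles. We proceed in three steps.

(a) In equilibrium, leaving the characteristic has exponentially small probability. This follows from a weighted $L^2$ estimate.

(b) The environments in which *some* second class particle is likely to deviate are therefore exponentially rare. They remain so if a small fraction of the sites may be altered.

(c) Any configuration with a nearly linear height soon evolves into one that is close to equilibrium, up to such an alteration and a small entropy cost. It therefore leaves the exceptional set.

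Theorem 2 has a separate proof, based on convexity.

1.3. *Organization of the paper.* Section 2 proves the equilibrium bound. Section 3 gives hydrodynamic estimates with polynomial errors. Theorem 1 is proved in Section 4 and Theorem 2 in Section 5.

Constants $C$ depend only on $p$ and may change from line to line. We write $\mathcal O(a)$ for a random variable whose absolute value has *expectation* at most $Ca$.

**2. A large deviation bound in equilibrium.** The aim of this section is the following estimate.

PROPOSITION 4. *Let the sites other than the origin be distributed according to $\nu_c$. For all $c\in[0,1]$, $\varepsilon\in(0,1]$ and $t>0$,*
$$\mathbb P(|X(t)-v(c)t|\ge\varepsilon t)\le C\varepsilon^{-3}\exp(-\varepsilon^4t/C).$$

Large deviation bounds for the TASEP are in [25], and variance bounds for general kernels in [22]. We combine the orthogonal expansion used in [18, 22] with exponential weights in the manner of Davies [8]. The sign of $\gamma$ plays no role in this section.

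By continuity we may take $0<c<1$. Set
$$b=1-2c,\qquad \beta=2\sqrt{c(1-c)},\qquad \omega_x=2(\eta(x)-c)/\beta .$$
The products $\omega_A=\prod_{x\in A}\omega_x$ over finite sets $A$ form an orthonormal basis of $L^2(\nu_c)$, and we write $g=\sum_Ag(A)\omega_A$. The adjoint $L^*$ is the exclusion generator with kernel $p(-\,\cdot)$. On cylinder functions of mean zero, define $W$ by
$$W\omega_A=e^{\theta\max A}\omega_A .$$

LEMMA 5. *For $0\le\theta\le1$ and every cylinder function $g$ of mean zero,*
$$\langle g,WL^*W^{-1}g\rangle\le(\theta v(c)+C\theta^{4/3})\|g\|^2 .$$

PROOF. With $p_\pm(z)=(p(z)\pm p(-z))/2$,
$$L^*=\sum_{x<y}\big[p_+(y-x)+p_-(y-x)(\eta(y)-\eta(x))\big]\nabla_{xy}.$$
Let $Q_x$ act on the variable at $x$ by $Q_x1=0$ and $Q_x\omega_x=\beta+b\omega_x$. Let $T_{xy}$ act on the variables at $x,y$ by $T_{xy}1=0$ and
$$T_{xy}\omega_x=b\omega_y-\beta\omega_x\omega_y,\qquad T_{xy}\omega_y=-b\omega_x+\beta\omega_x\omega_y,\qquad T_{xy}(\omega_x\omega_y)=\beta(\omega_x-\omega_y).$$
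Using $\omega_x^2=1+2b\omega_x/\beta$, one checks on these four basis elements that
$$(\eta(y)-\eta(x))\nabla_{xy}=T_{xy}+Q_x-Q_y .$$
For fixed $y-x$, the $Q$ terms cancel in the sum over $x$.

For $x<y$ and a finite set $B$ containing neither, put
$$g_1=g(B\cup\{x\}),\qquad g_2=g(B\cup\{y\}),\qquad g_3=g(B\cup\{x,y\}).$$
Put also $z=y-x$ and $d=\max(B\cup\{y\})-\max(B\cup\{x\})$. The Dirichlet form is $\mathcal D=\sum_{x<y,B}p_+(z)(g_1-g_2)^2$. The sets $B\cup\{y\}$ and $B\cup\{x,y\}$ have the same maximum, so the terms $g_2g_3$ cancel, and
$$\langle g,WL^*W^{-1}g\rangle=-\mathcal D+2\sum_{x<y,B}\Big[p_+(z)(\cosh(\theta d)-1)g_1g_2+p_-(z)\sinh(\theta d)(bg_1g_2-\beta g_1g_3)\Big].$$

Only terms with $z\le R$ and $y=\max(B\cup\{y\})$ contribute to the last sum. Each set occurs in a bounded number of these. Up to an error $C\theta^2\|g\|^2$, we may therefore drop the cosh terms and replace $\sinh(\theta d)$ by $\theta d$.

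Call a set *crowded* if it has at least two elements and its two largest are within distance $R$. Let $\Gamma=\sum_{A\text{ crowded}}g(A)^2$. In a contributing term, $B\cup\{x,y\}$ is always crowded. So the $g_1g_3$ terms, and the terms with $B\cup\{y\}$ crowded, total at most $C\theta\|g\|\sqrt\Gamma$.

If $B\cup\{y\}$ is not crowded, then every $z\in\{1,\dots,R\}$ occurs, and $d=z$. Write $g_1g_2=g_2^2+g_2(g_1-g_2)$, and use $|p_-|\le p_+$ and $2b\sum_{z>0}zp_-(z)=v(c)$. These terms total at most $\theta v(c)(\|g\|^2-\Gamma)+C\theta\|g\|\sqrt{\mathcal D}$. Altogether,
$$\langle g,WL^*W^{-1}g\rangle\le-\mathcal D+(\theta v(c)+C\theta^2)\|g\|^2+C\theta\|g\|(\sqrt{\mathcal D}+\sqrt\Gamma).\tag{6}$$

For crowded $A$ and $k\ge0$, let $A_k$ be $A$ with its largest element moved $kR$ steps to the right. Distinct pairs $(A,k)$ give distinct sets. By the Cauchy–Schwarz inequality,
$$\Gamma=\sum_{A,k}\big(g(A_k)^2-g(A_{k+1})^2\big)\le2\|g\|\sqrt{\mathcal D/p_+(R)} .$$
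By Young's inequality, the last term of (6) is thus at most $\mathcal D+C\theta^{4/3}\|g\|^2$. □

PROOF OF PROPOSITION 4. Conditioning a stationary process on its initial value at the origin gives
$$\mathbb P(X(t)=x)=\langle\omega_0,e^{tL}\omega_x\rangle=\langle e^{tL^*}\omega_0,\omega_x\rangle .$$
Let $\Pi_n$ be the orthogonal projection on the span of the $\omega_A$ with $\emptyset\ne A\subset[-n,n]$, and let $L_n=\Pi_nL^*\Pi_n$. Since $W$ commutes with $\Pi_n$, Lemma 5 gives
$$\|We^{tL_n}\omega_0\|\le\exp\big((\theta v(c)+C\theta^{4/3})t\big).$$
The $L_n$ are dissipative, and on each cylinder function of mean zero they agree with $L^*$ for large $n$. Such functions form a core in the mean zero subspace [19]. By the Trotter–Kato theorem ([9], Theorem 1.6.1), $e^{tL_n}\omega_0\to e^{tL^*}\omega_0$ in $L^2$. Hence
$$\mathbb P(X(t)=x)\le\exp\big(-\theta(x-v(c)t)+C\theta^{4/3}t\big).$$
Take $\theta=(\varepsilon/2C)^3$ and sum over $x\ge(v(c)+\varepsilon)t$. The other tail follows by reflection. □

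**3. Hydrodynamic estimates for the heights.** Assume (1), so that
$$\Delta(t):=\sup_{|y|\le11Kt}|H_0(y)-h(0,y)|=o(t).$$
We shall show that strictly inside the fan this initial error is irrelevant.

PROPOSITION 6. *For $t\ge1$, outside probability $Ct^{-1/30}$,*
$$|H_t(x)-h(t,x)|\le\Delta(t)+2t^{29/30}\qquad\text{for all }|x|\le10Kt .$$
*If $\lambda>\rho$ and $J$ is a compact interval in the interior of $I$, the same holds for $x\in tJ$ with $\Delta(t)$ replaced by a constant depending on $J$ and $\eta_0$.*

The lemmas leading to this result hold for arbitrary initial configurations. With overtaking, the order of two height functions is not preserved. The first lemma bounds the defect. It is a quantitative form of the macroscopic stability of Bramson and Mountford [5].

LEMMA 7. *Let $H,H'$ be the heights of two processes $\eta,\eta'$, with any additive constants. For $t\ge1$ and all $x$,*
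$$H_t(x)-H_t'(x)\ge\min_{|y-x|\le Kt}\big(H_0(y)-H_0'(y)\big)-\mathcal O(t^{2/3}).$$

PROOF. Make $\eta_0'$ equal to $\eta_0$ outside $[x-Kt,x+Kt]$, keeping $H_0'$ unchanged inside. By finite propagation this changes $H_t'(x)$ by $\mathcal O(1)$. There are now at most $Ct$ discrepancies. After adding a constant, we may assume that $D=H-H'$ is nonnegative everywhere at time 0. The value $D(\infty)$ does not change in time.

Let $\sigma=\eta-\eta'$ and $M=d_0+R$. Define the *level* of a site $y$ by
$$m(y)=\tfrac12\big(D(y+M)+D(y-M-1)\big)=D(\infty)+\sum_{y'}k(y'-y)\sigma(y').$$
Here $k(z)$ is $0$ for $z<-M$, $\frac12$ for $|z|\le M$, and $1$ for $z>M$, so that $k(z)+k(-z)=1$. The function $m$ is 1-Lipschitz. A ring changes it by at most 1, and only within a bounded distance. For small $\theta>0$ let
$$\Phi=\sum_y|\sigma(y)|e^{-\theta m(y)} .$$

Number the discrepancies, with positions $y_i$ and signs $\sigma_i$. Suppose that the $i$th one moves, changing $k(y_j-y_i)$ by $\delta_j$ for $j\neq i$. Its level changes by $\sum_j\delta_j\sigma_j$, and that of the $j$th changes by $-\delta_j\sigma_i$. So $\Phi$ changes by
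$$e^{-\theta m(y_i)}\Big(-\theta\sum_j\delta_j(\sigma_j-\sigma_i)+O(\theta^2)\Big).$$
The first order term vanishes unless there is an *opposite* discrepancy at a distance in $[d_0,M+R]$. An annihilation involving $y_i$ lowers $\Phi$ by at least $\frac12e^{-\theta m(y_i)}$, if $\theta$ is small.

Let $r(y)$ be the least number of rings inside $[y-M',y+M']$ that can produce an annihilation, with $r(y)=\infty$ if this is impossible. By Lemma 3 we can fix $M'$ so that $r(y_i)<\infty$ whenever the first order term above is nonzero. As $r(y)$ depends on finitely many sites, its finite values are bounded by some $n_0$. Put
$$\Psi_n=\sum_ye^{-\theta m(y)}\mathbf 1\{r(y)\le n\}\le C\Phi .$$
For the generator $\mathcal L$ of the coupled process there is $c_1>0$ such that
$$\mathcal L\Phi\le C\theta^2\Phi+C\theta\Psi_{n_0}-c_1\Psi_1,\qquad \mathcal L\Psi_n\ge c_1\Psi_{n+1}-C\Psi_n .$$
The first inequality summarizes the preceding paragraph. For the second, each term of $\Psi_n$ is altered at a bounded rate, and if $r(y)=n+1$ then some ring makes $r(y)=n$.

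Let $\tilde\Phi=\Phi-\sum_{n=1}^{n_0-1}\varepsilon^n\Psi_n$. For a small fixed $\varepsilon$ we have $\Phi/2\le\tilde\Phi\le\Phi$ and
$$\mathcal L\tilde\Phi\le C\theta^2\Phi+C\theta\Psi_{n_0}-\frac{c_1}2\sum_{n=1}^{n_0}\varepsilon^{n-1}\Psi_n\le C\theta^2\tilde\Phi,$$
provided $\theta$ is at most some $\theta_0>0$. Take $\theta=\theta_0/\sqrt t$. Since $\Phi_0\le Ct$, Gronwall's lemma gives $\mathbb E\Phi_t\le Ct$.

A negative minimum of $D_t$ is attained next to a discrepancy, so $\exp(\theta(\min D_t)^-)\le1+C\Phi_t$. By Jensen's inequality,
$$\mathbb E(\min D_t)^-\le C\sqrt t\log(1+Ct)\le Ct^{2/3}.\qquad\square$$

COROLLARY 8. *For $c\in[0,1]$, $t\ge1$ and all $x$,*
$$\min_{|y-x|\le Kt}(H_0(y)+cy)-\mathcal O(t^{2/3})\le H_t(x)-tG(c)+cx\le\max_{|y-x|\le Kt}(H_0(y)+cy)+\mathcal O(t^{2/3}).$$

PROOF. We may assume that $x$ is an integer. Apply Lemma 7 in both directions, with $\eta'$ stationary of law $\nu_c$ and $H_0'(x)=-cx$. By Doob's inequality, $\max_{|y-x|\le Kt}|H_0'(y)+cy|=\mathcal O(\sqrt t)$.

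It remains to estimate the current $j(x)=H_t'(x)-H_0'(x)$, whose mean is $tG(c)$. Let $n=\lceil3Kt\rceil$. Then
$$j(x)-j(x+n)=\sum_{x<y\le x+n}(\eta_t'(y)-\eta_0'(y))=\mathcal O(\sqrt t).$$
By finite propagation, $j(x)$ and $j(x+n)$ are within $\mathcal O(1)$ of two i.i.d. variables. Hence $j(x)=tG(c)+\mathcal O(\sqrt t)$. □

The next two lemmas quantify the one block estimate of [15]; see also [16]. Given $N\ge2$, cut $\mathbb Z$ into *blocks* of length $\ell=\lceil N^{1/5}\rceil$. Let $\bar\eta(x)$ be the density of $\eta$ in the block containing $\lceil x\rceil$.

Let $\Lambda$ be a union of consecutive blocks with $|\Lambda|\le10KN$, and let $\mu_s$ be the law of $\eta_s$ on $\Lambda$. Let $\hat\mu_s$ be the law obtained by applying an independent uniform permutation in each block. Finally, let $d_s$ be the least expected Hamming distance over all couplings of $\mu_s$ and $\hat\mu_s$.

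LEMMA 9. *For every initial law, $\int_0^Nd_s\,ds\le CN^{9/5}$.*

PROOF. By finite propagation we may work on a torus of length $CN$ containing $\Lambda$, at a cost of at most $CN^3e^{-N}$. The uniform measure on configurations is invariant. Let $f_s$ be the density of the process with respect to it, and put
$$\mathcal D_k(s)=\sum_{x,x+1\in\text{block }k}\|\nabla_{x,x+1}\sqrt{f_s}\|_2^2 .$$
Since the support of $p$ generates $\mathbb Z$, a nearest neighbor exchange is a product of boundedly many nearby exchanges with $p_+>0$. So $\sum_k\mathcal D_k(s)\le C\langle\sqrt{f_s},-L\sqrt{f_s}\rangle$. The time integral of this Dirichlet form is at most the initial relative entropy ([16], Appendix 1), which is at most $CN$. Thus
$$\int_0^N\sum_k\mathcal D_k(s)\,ds\le CN.\tag{7}$$

Let $E_k$ denote averaging over the permutations of block $k$. The spectral gap of symmetric exclusion on $\ell$ sites is at least $1/(C\ell^2)$, whatever the number of particles [21]. With $g=\sqrt{f_s}$, it follows that
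$$\|f_s-E_kf_s\|_1\le2\|g^2-(E_kg)^2\|_1\le4\|g-E_kg\|_2\le C\ell\sqrt{\mathcal D_k(s)} .$$

Now shuffle the blocks one at a time. The $E_k$ commute and contract $L^1$, so the $k$th shuffle changes the law by at most $C\ell\sqrt{\mathcal D_k(s)}$ in total variation. It preserves the marginal outside block $k$, so its Hamming cost is at most $\ell$ times this. Therefore
$$d_s\le C\ell^2\sum_k\sqrt{\mathcal D_k(s)}\le C\ell^{3/2}N^{1/2}\Big(\sum_k\mathcal D_k(s)\Big)^{1/2}.$$
Integrate, and use (7) and the Cauchy–Schwarz inequality. □

LEMMA 10. *For every initial law, $|w|\le\gamma$, $0\le S\le N$, and every interval $[y,y']$ of length at most $6KN$,*
$$\int_y^{y'}\big(H_S(x+wS)-H_0(x)\big)\,dx=\int_0^S\!\!\int_y^{y'}G_w\big(\bar\eta_s(x+ws)\big)\,dx\,ds+\mathcal O(N^{9/5}).$$

PROOF. Choose $\Lambda$ containing all the intervals $I_s=[y+ws,y'+ws]$, $s\le S$. The process $\int_{I_s}H_s$ has bounded jumps, which occur at rate at most $CN$. So its martingale part at time $S$ is $\mathcal O(N)$. Its drift is
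$$\sum_{x,x'\in I_s}(x'-x)p(x'-x)\eta_s(x)(1-\eta_s(x'))-w\sum_{x\in I_s}\eta_s(x)+O(1).$$
Up to $O(\ell+N/\ell)$, this equals $\int_{I_s}G_w(\bar\eta_s)+F_s(\eta_s)$, where
$$F_s(\eta)=\sum_{\text{blocks }B\subset I_s}\Big[\sum_{x,x'\in B}(x'-x)p(x'-x)\eta(x)(1-\eta(x'))-\sum_{x\in B}G(\bar\eta(x))\Big].$$
Under $\hat\mu_s$, given the block densities, the brackets are independent, are bounded by $C\ell$, and have means $O(1)$. Also, $F_s$ is $C$-Lipschitz for the Hamming distance. Hence
$$\mathbb E|F_s(\eta_s)|\le C(N/\ell+\sqrt{N\ell}+d_s),$$
and Lemma 9 finishes the proof. □

PROOF OF PROPOSITION 6. We may assume $t\ge2$. It suffices to show, for each fixed $x$, that
$$|H_t(x)-h(t,x)|\le\Delta(t)+\mathcal O(t^{9/10}),\tag{8}$$
with a constant in place of $\Delta(t)$ when $x\in tJ$. Indeed, take a grid of mesh at most $t^{29/30}$ with at most $Ct^{1/30}$ points. At each point the random error exceeds $t^{29/30}$ with probability at most $Ct^{-2/30}$, and $H_t-h(t,\cdot)$ is 1-Lipschitz.

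*The case $\lambda>\rho$.* Let $c=u(x/t)$. Then $h(0,y)+cy\ge0$ for all $y$, so Corollary 8 gives the lower bound in (8). If $x\in tJ$, then $c$ stays away from $\lambda$ and $\rho$. By (1), $H_0(y)+cy$ is then bounded below, uniformly in $y$ and $c$, which gives the improved lower bound.

For the upper bound, apply Lemma 10 with $N=S=t$, $w=v(c)$, $y=x-wt$ and $y'=y+t^{9/10}$, and divide by $t^{9/10}$. By (2),
$$H_t(x)\le H_0(y)+tG_w(c)+\mathcal O(t^{9/10})=h(t,x)+H_0(y)+cy+\mathcal O(t^{9/10}).$$
If $x/t\in I$, then $y=0$. Otherwise $cy=-h(0,y)$. This proves both upper bounds.

*The case $\lambda\le\rho$.* Now $h(t,x)=\min_{c\in\{\lambda,\rho\}}(tG(c)-cx)$, so Corollary 8 gives the upper bound. For the lower bound, Lemma 7 lets us replace $\eta$ by the process $\zeta$ started from $\nu_{\lambda,\rho}$, at a cost of $\Delta(t)+\mathcal O(t^{2/3})$.

The process $\zeta$ lies between stationary processes of densities $\lambda$ and $\rho$. Its block densities are thus within $\mathcal O(\ell^{-1/2})$ of $[\lambda,\rho]$. On this interval the concave function $G_{w_*}$ is at least $G_{w_*}(\lambda)=G_{w_*}(\rho)$. Lemma 10, used as above with $w=w_*$ and $y=0$, gives
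$$H_t^\zeta(w_*t)\ge h(t,w_*t)-\mathcal O(t^{9/10}).$$
To pass from $w_*t$ to $x$, bound $\zeta_t$ above by the process of density $\rho$ if $x>w_*t$, and below by that of density $\lambda$ if $x<w_*t$. The additional error is $\mathcal O(\sqrt t)$. □

**4. Almost sure convergence of the speed.** We first extend Proposition 4 to every configuration whose height is nearly linear. Nothing is assumed about its microscopic structure.

PROPOSITION 11. *Let $N\ge2$, $\delta\ge N^{-1/10}$ and $c\in[0,1]$. If $|H_0(x)+cx|\le\delta N$ for all $|x|\le5KN$, then*
$$\mathbb P\big(|X(N)-v(c)N|>C\delta^{1/20}N\big)\le CN^{-1/10}.$$

PROOF. By (5) we may assume that $\delta$ is smaller than a fixed constant, and hence that $N$ is large. Replace $c$ by the nearest point of $[\delta,1-\delta]$. This changes $v(c)$ by at most $C\delta$, and the hypothesis holds with $C\delta N$. Set
$$w=v(c),\qquad S=\delta^{1/2}N,\qquad r=\delta^{1/4},\qquad\varepsilon=\delta^{1/20}.$$
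Let $\Lambda$ be the smallest union of blocks containing $[-2KN,2KN]$.

*Step 1: the block densities are usually close to $c$.* By Corollary 8, for $|x|\le3KN$,
$$H_S(x+wS)-H_0(x)\ge SG_w(c)-C\delta N-\mathcal O(N^{2/3}).$$
Integrate over $x$, and compare with Lemma 10 and (2). The moving interval always contains $\Lambda$, so
$$\int_0^S\sum_{x\in\Lambda}(\bar\eta_s(x)-c)^2\,ds\le C\delta N^2+\mathcal O(N^{9/5}).$$
Outside probability $CN^{-1/10}$, the right side is at most $C\delta N^2$. By the Cauchy–Schwarz inequality, the average over $[0,S]$ of $\sum_\Lambda|\bar\eta_s(x)-c|$ is then at most $C_1rN$, for a constant $C_1$.

Call $\xi\in\{0,1\}^\Lambda$ *flat* if $\sum_\Lambda|\bar\xi(x)-c|\le2C_1rN$. We have shown that, outside probability $CN^{-1/10}$, $\eta_s$ is flat for at least half of the times in $[0,S]$.

*Step 2: bad environments are rare in equilibrium.* For a configuration $\eta$, put a second class particle at $x$, overwriting $\eta(x)$. Let $q(\eta,x)$ be the probability that at time $N$ it is at distance at least $\varepsilon N$ from $x+wN$.

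Call $\xi\in\{0,1\}^\Lambda$ *bad* if $q(\eta,x)>2/N$ for some extension $\eta$ of $\xi$ and some $|x|\le KN$. By finite propagation, $q(\eta,x)>1/N$ then holds for every extension. Proposition 4 and Markov's inequality give
$$\nu_c(\text{bad})\le CN^2\varepsilon^{-3}\exp(-\delta^{1/5}N/C).\tag{9}$$

Let $\mathcal B$ be the set of configurations within Hamming distance $rN$ of one that is both flat and bad. There are at most $\exp(CrN\log(1/\delta))$ ways to alter up to $rN$ sites. Altering one site multiplies the $\nu_c$-weight by at most $1/\delta$. Hence
$$\nu_c(\mathcal B)\le\exp\big(CrN\log(1/\delta)\big)\,\nu_c(\text{bad}).\tag{10}$$

*Step 3: the process is rarely both flat and bad.* Let $\mathcal E(a|c)$ be the relative entropy of Bernoulli$(a)$ with respect to Bernoulli$(c)$. Convexity in $a$ gives $\mathcal E(a|c)\le|a-c|(1+\log(1/\delta))$. If $\xi$ has $n_k$ particles in block $k$, the usual bound on binomial coefficients gives
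$$\hat\mu_s(\xi)\le\prod_k\binom{\ell}{n_k}^{-1}\le\nu_c(\xi)\prod_k(\ell+1)\,e^{\ell\,\mathcal E(n_k/\ell\,|\,c)} .$$
For $\xi\in\mathcal B$ we have $\sum_\Lambda|\bar\xi(x)-c|\le(2C_1+1)rN$. Also $\ell^{-1}\log(\ell+1)\le Cr$. So the last product is at most $\exp(CrN\log(1/\delta))$.

For small $\delta$, the quantity $r\log(1/\delta)$ is negligible compared with $\delta^{1/5}$. Thus (9) and (10) yield $\hat\mu_s(\mathcal B)\le1/N$. Coupling $\mu_s$ with $\hat\mu_s$, we obtain
$$\mathbb P(\eta_s\text{ is flat and bad})\le\frac1N+\frac{d_s}{rN}.$$
By Lemma 9, the average of this bound over $[0,S]$ is at most $CN^{-1/5}\delta^{-3/4}\le CN^{-1/10}$. So, outside probability $CN^{-1/10}$, $\eta_s$ is flat and bad for less than half of the times in $[0,S]$.

*Step 4: conclusion.* Let $\tau$ be the first time at which $\eta_s$ is not bad. By Steps 1 and 3, $\tau\le S$ outside probability $CN^{-1/10}$. By (5), outside a further probability $C/S$,
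$$|X(\tau)|+|X(\tau+N)-X(N)|\le CS\le KN .$$
On the event $\{\tau\le S,\ |X(\tau)|\le KN\}$, the strong Markov property gives
$$|X(\tau+N)-X(\tau)-wN|<\varepsilon N$$
with conditional probability at least $1-2/N$. The proposition follows. □

PROOF OF THEOREM 1. Write $V(t)=X(t)/t$. Almost surely $\mathcal N(t)=2t+o(t^{2/3})$. By (5), almost surely for all large $s$,
$$|V(s)|\le K,\qquad |V(t)-V(s)|\le C\Big(\frac{t-s}s+s^{-1/3}\Big)\quad\text{for }s\le t\le2s.\tag{11}$$

We first consider one time step. Let $2\le N\le t$ with $N/t\ge N^{-1/10}$. Suppose that at time $t$
$$|H_t(x)-h(t,x)|\le3N^2/t\qquad\text{for }|x-X(t)|\le5KN.\tag{12}$$
If $\lambda\le\rho$, suppose also that this interval avoids $w_*t$. Then $u$ is $C$-Lipschitz on the corresponding interval of speeds. So the configuration seen from $X(t)$ satisfies the hypothesis of Proposition 11, with $c=u(V(t))$ and $\delta=CN/t$. Outside conditional probability $CN^{-1/10}$, we get
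$$V(t+N)-V(t)=\frac N{t+N}\Big(v\big(u(V(t))\big)-V(t)+\vartheta\Big),\qquad|\vartheta|\le C(N/t)^{1/20}.\tag{13}$$

*All limit points lie in $I$.* Fix a small $\alpha>0$, and take $t_k=(1+\alpha)^k$ and $N=\alpha t_k$. By Proposition 6, (11) and the Borel–Cantelli lemma, (12) holds at $t_k$ for all large $k$. By the same lemma, (13) holds for all large $k$ such that $\operatorname{dist}(V(t_k),I)>5K\alpha$.

To the right of $I$ we have $v(u(w))=v(\rho)\le\max I$. To the left we have $v(u(w))=v(\lambda)\ge\min I$. So, for a suitable $C_2$, whenever $\operatorname{dist}(V(t_k),I)>C_2\alpha^{1/20}$ the next step moves $V$ toward $I$ by at least $\alpha^{21/20}$. By (11), $V$ eventually varies by at most $C\alpha$ during each step. Thus
$$\limsup_{t\to\infty}\operatorname{dist}(V(t),I)\le C\alpha^{1/20}\qquad\text{a.s.}$$
Letting $\alpha\to0$ proves the claim, and with it part (a).

*There is no oscillation inside the fan.* Let $\lambda>\rho$, and let $J$ be a compact interval in the interior of $I$. Now take
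$$t_0=3,\qquad N_k=t_k^{59/60},\qquad t_{k+1}=t_k+N_k,$$
so that $N_k^2/t_k=t_k^{29/30}$. Apply the second part of Proposition 6 to a slightly larger interval than $J$. For large $k$, the probability that $V(t_k)\in J$ and (13) fails is then at most $Ct_k^{-1/30}$.

On $J$ we have $v(u(w))=w$. On the exceptional event we use (5) and the Cauchy–Schwarz inequality. For large $k$ this gives
$$\mathbb E\big[\,|V(t_{k+1})-V(t_k)|\,;\ V(t_k)\in J\big]\le CN_k\,t_k^{-1-1/1200}.$$
Since $N_k=t_{k+1}-t_k$ and $\kappa<1/1200$, comparison with an integral shows that
$$\sum_kt_k^\kappa\,|V(t_{k+1})-V(t_k)|\,\mathbf 1\{V(t_k)\in J\}<\infty\qquad\text{a.s.}\tag{14}$$
This holds simultaneously for all $J$ with rational endpoints.

By (11), the oscillation of $V$ on $[t_k,t_{k+1}]$ is $O(t_k^{-1/60})$. If $\liminf V<\limsup V$, then $V(t_k)$ crosses some nondegenerate such $J$ infinitely often. Each late crossing adds at least $|J|/2$ to the series (14), which is impossible. So $V(t)$ converges to some $U\in I$.

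If $U$ is in the interior of $I$, then $V(t_k)$ eventually stays in one such $J$, and (14) gives $|V(t_k)-U|=O(t_k^{-\kappa})$. With (11), this proves (b). Finally, the initial law in (c) satisfies (1) almost surely, and (4) identifies the law of $U$. □

**5. Unbounded jumps.** We now prove Theorem 2, using none of Sections 2–4. We relabel particles at an intermediate time, as in [3]. The use of convexity is inspired by Brenier's $L^2$ formulation of conservation laws [26] and by the asymptotics of nonexpansive maps [17].

Let $\xi^\rho\le\xi^\lambda$ be stationary processes of densities $\rho$ and $\lambda$, with the pairs $(\xi_0^\rho(x),\xi_0^\lambda(x))$ i.i.d. Call a site *active* when the two processes differ there. For $a\ge0$, define labels at time $a$ by
$$Y_a^a(x)=\begin{cases}-\infty,&\text{if }\xi_a^\rho(x)=1,\\ x,&\text{if }x\text{ is active},\\ +\infty,&\text{if }\xi_a^\lambda(x)=0.\end{cases}$$
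Afterward, a ring of $(x,y)$ gives the smaller of the two labels to $y$ and the larger to $x$. This defines $Y_t^a$ for $t\ge a$. The finite labels always occupy the active sites. Moreover, $\zeta_t^a=\mathbf 1\{Y_t^a\le0\}$ is an exclusion process, started at time $a$ from $\xi_a^\lambda$ on $x\le0$ and $\xi_a^\rho$ on $x>0$.

Given that the origin is active at time 0, the label 0 of $Y^0$ moves as the second class particle $X$ of Theorem 2. For $t\ge a$, let
$$Z_t=Y_t^a(X(t)),\qquad\text{so that }Z_a=X(a).$$
Probabilities involving $X$ and $Z$ are understood under this conditioning.

LEMMA 12. *As $a\to\infty$, uniformly in $t\ge a$ and in 1-Lipschitz functions $f$,*
$$\mathbb Ef(X(t)-Z_t)=\mathbb Ef(X(t-a))+o(a).$$

PROOF. Summing over the value of $Y_t^0(x)$ and translating gives
$$\mathbb E\zeta_t^a(x)=\rho+(\lambda-\rho)\,\mathbb P(X(t)-Z_t\ge x).$$
Compare this with (3) at time $t-a$. The number of discrepancies between two coupled processes cannot increase. So it suffices to couple $\zeta_a^a$ with $\nu_{\lambda,\rho}$ at expected Hamming distance $o(a)$.

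Let $\xi'$ be a stationary process of density $\lambda$ that shares with $\xi^\lambda$ the initial values and clocks inside $(-\infty,0]$, and uses fresh randomness otherwise. Define $\xi''$ from $\xi^\rho$ and $(0,\infty)$ in the same way. These two processes are independent. The left half of $\xi_a'$ and the right half of $\xi_a''$ therefore have joint law $\nu_{\lambda,\rho}$.

Let $n(s)$ be the expected number of discrepancies between $\xi_s^\lambda$ and $\xi_s'$ in $(-\infty,0]$. We show that $n(a)=o(a)$; the right half is treated identically.

Put $m_1=\sum|z|p(z)$. These discrepancies are created one at a time, by rings of either system joining the two half-lines. Such rings have total rate $2m_1$. Hence
$$n(0)=0,\qquad n(a)\le n(s)+2m_1(a-s)\quad\text{for }s\le a,\tag{15}$$
and the expected number of annihilations in $(-\infty,0]$ up to time $a+1$ is at most $Ca$.

Fix a large $M$. The expected number of discrepancies created up to time $a$ by rings longer than $Ma/2$ is $o(a)$. Each discrepancy travels an expected distance of at most $2m_1a$. So at any time $s\le a$, the expected number to the left of $-Ma$ is at most $Ca/M+o(a)$.

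Cut $[-Ma,0]$ into blocks of a fixed length $\ell$. Call a block *mixed* if it contains opposite discrepancies at distance at least $d_0$. Leave aside a bounded number of blocks near the origin. By Lemma 3, any other mixed block produces an annihilation in $(-\infty,0]$, within unit time and distance $C_\ell$, with probability at least $1/C_\ell$. Thus the expected time integral over $[0,a]$ of the number of mixed blocks is at most $C_\ell'a$.

A block that is not mixed has at most $|\sum(\xi_s^\lambda-\xi_s')|+4d_0$ discrepancies, the sum being over the block. This bound has mean at most $C\sqrt\ell$. Therefore
$$\limsup_{a\to\infty}\frac1{a^2}\int_0^an(s)\,ds\le\frac CM+\frac{CM}{\sqrt\ell}.$$
Let $\ell\to\infty$ and then $M\to\infty$. By (15) the integral is at least $n(a)^2/(4m_1)$, so $n(a)=o(a)$. □

LEMMA 13. *Fix $a>0$ and let $\psi(z)=\sqrt{a^2+z^2}$. Then $\mathbb E\psi(Z_t)$ is nonincreasing in $t\ge a$, and almost surely $Z_t$ is eventually constant.*

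PROOF. Each finite label $j$ of $Y^0$ has a *partner* $j'$, the label of $Y^a$ at the same site. Partners change only when a ring joins labels $j<k$ with $j'>k'$. They are then exchanged, and the sum of $\psi(\text{partner}-\text{label})$ over the two labels drops by
$$\psi(j'-j)+\psi(k'-k)-\psi(k'-j)-\psi(j'-k)=\int_j^k\!\!\int_{k'}^{j'}\psi''(y-x)\,dy\,dx>0.\tag{16}$$

The change $j'-k'$ is at most the length of the ring plus the absolute displacements of the labels $j'$ and $k'$. Since $m_1<\infty$, the total variation of $Z$ on bounded time intervals is thus integrable. By translation invariance, the exchanges involving label 0 have the same expected total effect on label 0 as on the other labels involved. Hence $\mathbb E\psi(Z_a)-\mathbb E\psi(Z_t)$ is half the expected sum of (16) over these exchanges up to time $t$. This proves monotonicity, and shows that the sum over all times is almost surely finite.

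An exchange of label 0 made while $|Z|\le M$ contributes at least $\min_{|z|\le M+2}\psi''(z)>0$. So for each $M$ there are finitely many such exchanges. Either $Z_t$ is eventually constant, or $|Z_t|\to\infty$. Fatou's lemma excludes the second possibility. □

PROOF OF THEOREM 2. The increments of $X$ are dominated by those of a compound Poisson process of mean $2m_1t$. So $V(t)=X(t)/t$, $t\ge1$, is uniformly integrable. Let $F(t)=\mathbb E\sqrt{t^2+X(t)^2}$. By (4), $F(t)/t$ has a finite limit $F_\infty$.

Put $\Theta(t)=\arctan V(t)$ and $\Theta_t^a=\arctan(Z_t/a)$. Consider the vectors $P=(a,Z_t)$ and $Q=(t-a,X(t)-Z_t)$, whose sum is $(t,X(t))$. Projecting on the direction of this sum gives
$$|P+Q|\le|P|\cos(\Theta(t)-\Theta_t^a)+|Q| .$$
Since $|P|\ge a$, Lemmas 12 and 13 imply
$$a\,\mathbb E\big[1-\cos(\Theta(t)-\Theta_t^a)\big]\le F(a)+F(t-a)-F(t)+o(a),\tag{17}$$
where the error is uniform in $t\ge a$.

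Fix $a$ and $\varepsilon>0$, average (17) over $t\in[T,(1+\varepsilon)T]$, and let $T\to\infty$. The average of $F(t)-F(t-a)$ tends to $aF_\infty$. By Lemma 13, $\Theta_t^a$ converges almost surely to some $\Theta^a$. Also $\mathbb E|\Theta(t)-\Theta(T)|\le C\varepsilon$ on this interval. Letting $\varepsilon\to0$, we obtain
$$\limsup_{T\to\infty}\mathbb E\big[1-\cos(\Theta(T)-\Theta^a)\big]\le\frac{F(a)}a-F_\infty+o(1).$$
The right side tends to 0 as $a\to\infty$. All the angles lie in $(-\pi/2,\pi/2)$, so $\Theta(T)$ is Cauchy in $L^2$. By uniform integrability, $V(T)=\tan\Theta(T)$ converges in $L^1$. Its limit is uniform on $I$ by (4). □
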